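\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tS}{\widetilde S}
\newcommand{\Teich}{\mathcal T_S}
\newcommand{\bG}{\mathbf G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PSLtC}{\mathsf{PSL}(2,\C)}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Rigidity of the energy]{Rigidity of the Energy of Twisted Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
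A representation $\rho$ of the fundamental group of a closed surface $S$ in a simple Lie group $G$ has an energy function $E_\rho$ on Teichm\"uller space. We show that, once the genus is large compared with $\dim G$, this function is a complete invariant of Zariski dense discrete embeddings: it determines the symmetric space and the action on it. So do the lengths of the simple closed curves. For complex groups, for $\PGL(n,\R)$, and for Borel Anosov representations, we also prove Benoist's theorem on the interior of the limit cone using simple closed curves only. In these cases we settle a question raised by Goldman and Wentworth: the twisted harmonic maps stay in a compact core exactly when $G$ has rank one and $\rho$ is convex cocompact.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $S$ be a closed oriented surface of genus $g\ge2$, with fundamental group $\pi$ and Teichm\"uller space $\Teich$. Let $G$ be a noncompact simple Lie group with symmetric space $X$. A Zariski dense representation $\pi\xrightarrow{\rho}G$ and a conformal structure $\sigma$ determine an equivariant harmonic map $\tS\to X$ (Corlette~\cite{Corlette}). Its energy defines a function
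\begin{equation*}
\Teich\xrightarrow{E_\rho}\R .
\end{equation*}
Goldman and Wentworth~\cite{GW} studied $E_\rho$ as an invariant of discrete embeddings. They proved that it is proper when $\rho$ is convex cocompact, and that for $G=\PSLtC$ properness characterizes the quasi-Fuchsian embeddings. Our first result is that, in large genus, this invariant loses no information.

For each integer $d$ we shall find an integer $g_0(d)$ for which the following four statements hold. In each of them the groups have dimension at most $d$, and $g\ge g_0(d)$.

\begin{thmA}
For $i=1,2$ let $\pi\xrightarrow{\rho_i}G_i$ be a Zariski dense discrete embedding in a noncompact simple Lie group with symmetric space $X_i$. The following are equivalent:
\begin{enumerate}
\item $E_{\rho_1}=E_{\rho_2}$;
\item $\rho_1(\gamma)$ and $\rho_2(\gamma)$ have the same translation length for every nonseparating simple closed curve $\gamma$;
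\item an isometry $X_1\to X_2$ conjugates $\rho_1$ to $\rho_2$.
\end{enumerate}
\end{thmA}

The groups are not assumed isomorphic, and the representations need not be Anosov. Some condition on the genus is necessary. In genus two the hyperelliptic involution acts trivially on $\Teich$, but not on representations.

Dal'Bo and Kim~\cite{DK} proved that the lengths of \emph{all} closed curves determine a Zariski dense representation. Simple curves are much scarcer, and do not form a semigroup. Rigidity from simple curves alone was proved by Bridgeman--Canary~\cite{BC} for Kleinian surface groups. Bridgeman--Canary--Labourie~\cite{BCL} proved it for Hitchin representations in $\mathsf{PSL}(n,\R)$ and $g\ge3$, with length measured by the spectral radius. The passage from energy to simple lengths is due to Slegers~\cite{Slegers}.

An isometry of $X$ normalizing $\rho(\pi)$ induces a mapping class which preserves $E_\rho$. Such symmetries are the subject of \cite[Theorem~C]{GW}. There are no others:

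\begin{corB}
Let $\pi\xrightarrow{\rho}G$ be a Zariski dense discrete embedding. Every mapping class preserving $E_\rho$ is induced by an isometry of $X$ which normalizes $\rho(\pi)$.
\end{corB}

In higher rank, translation length is the norm of a vector, the \emph{Jordan projection} $\lambda$, which lies in a Weyl chamber $\fa^+\subset\fa$. By a theorem of Benoist~\cite{Benoist}, the closure of the union of the rays $\R_+\lambda(\rho(\gamma))$, $\gamma\in\pi$, has nonempty interior. Define the \emph{simple limit cone} in the same way, using only simple closed curves.

\begin{thmC}
Let $\pi\xrightarrow{\rho}G$ be a Zariski dense discrete embedding. Suppose that $G$ is complex, or that $G=\PGL(n,\R)$, or that $\rho$ is Borel Anosov. Then the simple limit cone of $\rho$ has nonempty interior in $\fa$.
\end{thmC}

This bears on a proposal in the last section of \cite{GW}. By Kleiner--Leeb~\cite{KL} and Quint~\cite{Quint}, a Zariski dense surface group is never convex cocompact in higher rank. Goldman and Wentworth pointed out that their argument needs less than convexity, and asked whether the weaker property could take its place. We call it a \emph{harmonic core}: a closed $\rho$-invariant set $N\subset X$ with compact quotient which contains, for each $\sigma$, the image of an equivariant harmonic map.

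\begin{thmD}
Under the hypotheses of Theorem~C, $\rho$ has a harmonic core if and only if $G$ has real rank one and $\rho$ is convex cocompact.
\end{thmD}

The example which accompanies the proposal in \cite{GW} is that of convex projective structures. We treat it for every $g\ge3$ in \S\ref{sec:when}.

The proofs have two main steps. In \S\ref{sec:dense} we find many disjoint subsurfaces in each of which the embedded arcs have Zariski dense holonomy. Arcs in disjoint subsurfaces can be chosen independently and concatenated, and this substitutes for the missing semigroup. Zariski density does not finish the proof, because an identity between lengths is not algebraic. In \S\ref{sec:twist} we use Dehn twists about two curves to differentiate such an identity, and its derivative is algebraic. The use of high powers of Dehn twists follows \cite{BC,BCL}.

The bound $g_0(d)$ involves Jordan's constant for finite linear groups and is very large. We do not obtain Theorem~A for every $g\ge3$, nor Theorems~C and~D for every discrete embedding in every real group.

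\section*{Notation and Terminology}

A \emph{simple Lie group} is the group $G$ of real points of a connected, adjoint, $\R$-simple algebraic group. Complex groups are regarded as real groups, in particular when we speak of Zariski density. We write $\bG$ for the group of complex points. The space $X$ carries any invariant Riemannian metric. A \emph{discrete embedding} is an injective homomorphism with discrete image.

The Cartan and Jordan projections $G\to\fa^+$ are denoted $\mu$ and $\lambda$. Thus $\mu(x)$ is the vector-valued distance from a basepoint $o\in X$ to $xo$, and $\lambda(x)=\lim\mu(x^n)/n$. The vector-valued distance is $1$-Lipschitz in each variable. The translation length of $x$ is $|x|=\|\lambda(x)\|$. Let $\Theta(x)$ be the set of simple roots $\theta$ with $\theta(\lambda(x))>0$. If it contains all simple roots, $x$ is \emph{loxodromic}. Loxodromic elements are semisimple. A \emph{Borel Anosov} representation is one which is Anosov for a minimal parabolic subgroup. It sends each nontrivial element to a loxodromic one, and in rank one it is convex cocompact.

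For each simple root $\theta$ there is an irreducible real representation $V_\theta$ of $G$ whose highest weight $\chi_\theta$ is a positive multiple of the fundamental weight of $\theta$ and has multiplicity one (Tits; see \cite{Benoist}). The spectral radius of $x$ on $V_\theta$ is $\exp\chi_\theta(\lambda(x))$. Moreover $\theta\in\Theta(x)$ if and only if $x$ is \emph{proximal} on $V_\theta$, that is, has a single, simple eigenvalue of largest modulus. Since fundamental weights are dual to simple coroots, there are constants $k_\theta>0$ with
\begin{equation}\label{eq:dual}
\langle v,w\rangle=\sum_\theta k_\theta\,\theta(v)\,\chi_\theta(w),\qquad v,w\in\fa .
\end{equation}

\section{Energy and simple closed curves}\label{sec:energy}

The energy of an equivariant map $f$ is $\int_S\|df\|^2\,dA$, and $E_\rho(\sigma)$ is the least such energy. Suppose that $(S,\sigma)$ contains a flat cylinder $\R/\Z\times[0,T]$ with core $\gamma$. Each of its circles is mapped to a path of length at least $|\rho(\gamma)|$. By the Cauchy--Schwarz inequality,
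\begin{equation}\label{eq:lower}
E_\rho(\sigma)\ \ge\ T\,|\rho(\gamma)|^2 .
\end{equation}

Fix a hyperbolic structure $\sigma_0$ and an essential simple closed curve $\gamma$. Let $\sigma_T$ be obtained by cutting along the geodesic $\gamma$ and inserting the cylinder $\R/\Z\times[0,T]$. The next lemma is essentially in \cite{Slegers}.

\begin{lemma}\label{lem:pinch}
$E_\rho(\sigma_T)/T\to|\rho(\gamma)|^2$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose a point $x$ which $\rho(\gamma)$ moves by at most $|\rho(\gamma)|+\varepsilon$. Choose a Lipschitz equivariant map which sends the axis of $\gamma$, at constant speed, to the broken geodesic through the points $\rho(\gamma)^nx$. Extend it over the cylinder, independently of the second coordinate. The energy is then at most $T(|\rho(\gamma)|+\varepsilon)^2+C_\varepsilon$. Combine this with \eqref{eq:lower}.
\end{proof}

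\section{Harmonic cores}\label{sec:cores}

In this section the genus is arbitrary. Let $\ell_0$ denote geodesic length for $\sigma_0$.

\begin{proposition}\label{prop:core}
Suppose that a discrete embedding $\rho$ has a harmonic core. Then there are a constant $\varepsilon_0>0$ and a ray in $\fa^+$ such that, for every oriented essential simple closed curve $\gamma$, the vector $\lambda(\rho(\gamma))$ lies on this ray and $|\rho(\gamma)|\ge\varepsilon_0\,\ell_0(\gamma)$.
\end{proposition}

\begin{proof}
We first show that the core $N$ contains an axis of $\rho(\gamma)$. By Lemma~\ref{lem:pinch}, the harmonic map for $\sigma_T$ has energy at most $|\rho(\gamma)|^2+o(1)$ on some circle of the inserted cylinder. This gives paths $\R\xrightarrow{c_T}N$ with
\begin{equation*}
c_T(t+1)=\rho(\gamma)c_T(t),\qquad \int_0^1\|c_T'\|^2\le|\rho(\gamma)|^2+o(1).
\end{equation*}
Translate $c_T$ by an element of $\rho(\pi)$ so that $c_T(0)$ lies in a fixed compact set. This replaces $\gamma$ by a conjugate, and by discreteness only finitely many conjugates occur. Apply the Arzel\`a--Ascoli theorem and translate back. We obtain a $\rho(\gamma)$-invariant path $c$ in $N$ whose period has length at most $|\rho(\gamma)|$. It is nonconstant, since $\rho(\gamma)$ has no fixed point. As $|\rho(\gamma)^n|=n|\rho(\gamma)|$, it traces a geodesic line. Parametrize it by arclength.

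The set $N$ lies within some distance $D$ of the orbit of $o$. For $k\in\Z$ choose $w_k\in\pi$ with $d_X(c(k),\rho(w_k)o)\le D$. By discreteness the elements $w_k^{-1}w_{k+1}$ lie in a fixed finite set. On the other hand, for a basepoint $s_0\in\tS$,
\begin{equation*}
|k-l|\ \le\ 2D+d_X(\rho(w_k)o,\rho(w_l)o)\ \le\ C+C\,d_{\tS}(w_ks_0,w_ls_0).
\end{equation*}
Hence $k\mapsto w_ks_0$ is a quasigeodesic of the hyperbolic plane $\tS$, with constants independent of $\gamma$. If $k$ is the integer part of $n|\rho(\gamma)|$, then $w_ks_0$ stays at bounded distance from $\gamma^ns_0$ as $n$ varies. Letting $n\to\infty$ gives the asserted inequality. By the Morse lemma, the quasigeodesic also lies at uniformly bounded Hausdorff distance from the axis of $\gamma$ in $\tS$.

Now let $\gamma_n$ be simple closed curves whose oriented axes in $\tS$ converge to that of a simple closed curve $\alpha$. Fix a large $m$. For large $n$, the points $s_0$ and $\alpha^ms_0$ lie at bounded distance from the axis of $\gamma_n$. Hence $o$ and $\rho(\alpha)^mo$ lie, in this order, at bounded distance from an axis of $\rho(\gamma_n)$. So $\mu(\rho(\alpha)^m)$ is at bounded distance from the ray through $\lambda(\rho(\gamma_n))$. These bounds do not depend on $m$ or $n$. Let $n\to\infty$, divide by $m$, and let $m\to\infty$. We find that the rays through $\lambda(\rho(\gamma_n))$ converge to the ray through $\lambda(\rho(\alpha))$.

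Finally let $\alpha,\alpha'$ be disjoint, nonisotopic, oriented simple closed geodesics, and let $\beta$ be one which crosses both. Apply to $\beta$ the Dehn twists $\tau_\alpha^{\pm n}\tau_{\alpha'}^{\pm n}$. For a suitable choice of signs, the resulting curves have lifts converging to the oriented axis of $\alpha$, and other lifts converging to that of $\alpha'$. Hence $\alpha$ and $\alpha'$ determine the same ray. The curve complex is connected, so all the rays agree.
\end{proof}

\section{Subsurfaces with dense holonomy}\label{sec:dense}

In this section $G$ is a product of simple Lie groups, of total dimension at most $d$. We assume that $\pi\xrightarrow{\rho}G$ is Zariski dense and that its projection to each factor is injective. The same then holds for the projection to each simple factor of $\bG$. Closures are Zariski closures in $\bG\subset\GL(d,\C)$. We shall use twice the following remark:
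\begin{quote}
$(*)$ If a connected closed normal subgroup of $\bG$ contains $\rho(a)$ for some $a\ne1$, then it equals $\bG$.
\end{quote}
Indeed, such a subgroup is a product of simple factors.

A \emph{piece} is a compact connected subsurface of $S$ with positive genus and connected boundary. The complement of finitely many disjoint pieces $B_1,\dots,B_k$ is connected. So there is a disc $D$ meeting each $B_i$ in an interval $[p_i,q_i]$ of $\partial D$, with the intervals in the given cyclic order. We may take $D$ to miss any further pieces disjoint from the $B_i$, and we put the basepoint in $D$. An embedded arc in $B_i$ from $p_i$ to $q_i$, closed up in $D$, defines an element of $\pi$. Let $A(B_i)$ be the set of these elements. Up to conjugacy it depends only on $B_i$. These sets have the following elementary properties.
\begin{itemize}
\item Each product $x_1\cdots x_k$ with $x_i\in A(B_i)$ is represented by a simple closed curve. It belongs to $A(B)$, where the piece $B=D\cup B_1\cup\dots\cup B_k$ is called the \emph{join} of the $B_i$.
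\item $A(B)$ contains $1$, and contains each standard generator of $\pi_1(B)$ or its inverse.
\item If $\alpha$ is a nonseparating simple closed curve in $B$, then $A(B)$ contains $a^mx$ for all $m\in\Z$, for some $x$ and some $a$ representing $\alpha$. These come from an arc crossing $\alpha$ once, by Dehn twisting.
\end{itemize}
Let $H(B)$ be the closure of $\rho(\pi_1(B))$. Call $B$ \emph{dense} if $H(B)=\bG$, and \emph{rich} if $\rho(A(B))$ is itself Zariski dense.

\begin{proposition}\label{prop:rich}
If $g$ is large enough in terms of $d$ and $k$, then $S$ contains $k$ disjoint rich pieces.
\end{proposition}

Pieces of large genus need not be dense, as one sees by bending a Fuchsian group along one curve. So the first task is to distribute the generators responsible for density among many pieces. We begin by removing finite component groups. The pigeonhole argument below is borrowed from Dunfield--Thurston~\cite{DT}.

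\begin{lemma}\label{lem:finite}
For each $m$ there is $n=n(d,m)$ such that every piece $B$ of genus at least $n$ contains a piece $R$ of genus $m$ with $\rho(\pi_1(R))\subset H(B)^0$.
\end{lemma}

\begin{proof}
A homomorphism from the fundamental group of a piece to a cyclic group lifts to $\Z$. It is therefore a multiple of the intersection number with a nonseparating simple closed curve. So it vanishes on a piece whose genus is smaller by one.

The group $F=H(B)/H(B)^0$ is the image of a finite subgroup of $H(B)$ (Borel--Serre~\cite[5.11]{BS}). By Jordan's theorem, $F$ has an abelian normal subgroup $F_0$ with at most $d$ generators and index at most $j=j(d)$. We can apply the first paragraph $d$ times. So it suffices to find a piece of large genus with trivial image in $F/F_0$.

Consider a piece of genus $j$ in $B$, with standard generators $a_i,b_i$. Two of the $j+1$ elements $1,a_1,a_1a_2,\dots,a_1\cdots a_j$ have the same image in $F/F_0$. Thus some nonseparating simple closed curve has trivial image. It lies in a piece of genus one with cyclic image. Take many disjoint pieces of this kind and attach them to one disc. Many of them have the same cyclic image. Their join has large genus and cyclic image, and the first paragraph applies to it.
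\end{proof}

\begin{lemma}\label{lem:dense}
If $g$ is large enough in terms of $d$ and $k$, then $S$ contains $k$ disjoint dense pieces.
\end{lemma}

\begin{proof}
We first find a piece $R$ containing disjoint pieces $R_0,\dots,R_k$, each of genus at least $2kd$, such that $H=H(R)$ is connected and $H(R_i)=H$ for all $i$.

Put $n_0=2kd$ and $n_{e+1}=n(d,(k+1)n_e)$. We claim that any piece $B$ of genus at least $n_{e+1}$ with $\dim H(B)\le e$ contains such an $R$. Take $R$ of genus $(k+1)n_e$ from Lemma~\ref{lem:finite}, and take $k+1$ disjoint pieces of genus $n_e$ in it. Either all of them have closure $H(B)^0$, and we are done, or one has closure of dimension less than $e$, and we use induction on $e$. So $R$ exists if $g>n_{d+1}$.

The complement of $R$ contains disjoint arcs with endpoints on $\partial R$ which, closed up in $R$, give elements $t_1,t_2,\dots$ generating $\pi$ together with $\pi_1(R)$. We claim that $H$ and at most $d$ of the $\rho(t_j)$ generate a dense subgroup. Start with $H$, and let $J$ be the identity component of the closed subgroup generated so far. If $J\neq\bG$, then by $(*)$ it is not normal, so some $\rho(t_j)$ does not normalize it. Adjoining this element increases the dimension. This proves the claim. Discard the unused arcs.

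Take $k$ disjoint parallel copies of each remaining arc. We join both ends of the $i$-th copy to $\partial R_i$, by disjoint arcs in
\begin{equation*}
R'=R\setminus\operatorname{int}(R_1\cup\dots\cup R_k).
\end{equation*}
This is possible because, in a connected surface of positive genus, any two boundary points are joined by a nonseparating arc. Cutting along it lowers the genus by at most one. We need at most $2kd$ arcs, and $R'$ contains $R_0$.

Let $B_i$ be a regular neighborhood of the union of $R_i$ and the arcs now attached to it. The $B_i$ are disjoint. The group $\pi_1(B_i)$ contains $\pi_1(R_i)$ and elements $r_jt_jr_j'$ with $r_j,r_j'\in\pi_1(R)$. The closure of its image contains $H$, hence $\rho(r_j)$ and $\rho(r'_j)$, hence each chosen $\rho(t_j)$. So it is $\bG$.

The complement of $\bigcup B_i$ is connected. Indeed the arcs do not disconnect $R'$, and each complementary region outside $R$ meets $\partial R$. If some $B_i$ has two boundary circles, attach to it a band in the complement running from one to the other. The complement stays connected. Repeating this turns every $B_i$ into a piece.
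\end{proof}

\begin{lemma}\label{lem:grow}
The join of $d(d+1)$ disjoint dense pieces is rich.
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_{d+1}$ be the sets $\rho(A(B_i))$ for $d+1$ consecutive pieces. Let $Y\subsetneq\bG$ be closed and irreducible. It suffices to show that the closure of $YA_1\cdots A_{d+1}$ has dimension greater than $\dim Y$, for we may then start from a point and repeat $d$ times.

Suppose not. The closure of $A_{d+1}$ contains a coset $Tx$, where $T$ is the identity component of the closure of $\langle\rho(a)\rangle$ for some $a\ne1$. For $w\in A_1\cdots A_d$, the closure of $YwT$ is irreducible, contains $Yw$, and has the same dimension. Hence
\begin{equation}\label{eq:stab}
Y\cdot wTw^{-1}=Y .
\end{equation}
Let $J_i$ be the group generated by the $wTw^{-1}$ with $w\in A_i\cdots A_d$, and put $J_{d+1}=T$. These groups are closed and connected. Since $1\in A_i$,
\begin{equation*}
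J_1\supset J_2\supset\dots\supset J_{d+1}.
\end{equation*}
Their dimensions lie between $1$ and $d$, so $J_i=J_{i+1}$ for some $i$. This group is normalized by $A_i$, which generates a dense subgroup. By $(*)$ it is $\bG$. Now \eqref{eq:stab} gives $Y=\bG$, a contradiction.
\end{proof}

Lemmas~\ref{lem:dense} and~\ref{lem:grow} prove Proposition~\ref{prop:rich}. We record two consequences.

\begin{lemma}\label{lem:curves}
\begin{enumerate}
\item In the join of two rich pieces, the elements represented by nonseparating simple closed curves have Zariski dense image. In particular one of them has semisimple image.
\item Let $\alpha_1,\dots,\alpha_r$ be nonseparating simple closed curves in disjoint pieces, and let $r$ further disjoint rich pieces be given. There are conjugates $a_i$ of $\rho(\alpha_i)$ and Zariski dense sets $U_i\subset G$ such that each element
\begin{equation*}
a_1^{n_1}u_1\cdots a_r^{n_r}u_r,\qquad n_i\in\Z,\quad u_i\in U_i,
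\end{equation*}
is the image of a nonseparating simple closed curve in the join of these $2r$ pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the products $x_1x_2$ with $x_1$ fixed and nonzero in homology. For (2), order the pieces so that the two kinds alternate. Use the elements $a^mx$ in the piece containing $\alpha_i$, and absorb $x$ into the next factor. The resulting curves cross $\alpha_1$ once, so they do not separate.
\end{proof}

From now on we use only a number of rich pieces bounded in terms of $d$, for groups of dimension at most $2d$. This defines $g_0(d)$.

\section{Twisting}\label{sec:twist}

Let $a\in G$ be semisimple, with $h=\lambda(a)\ne0$. For $\theta\in\Theta(a)$ let $p_\theta$ be the spectral projection onto the attracting line of $a$ in $V_\theta$. Define a regular function on $G$ by
\begin{equation*}
P_\theta(x)=\tr_{V_\theta}(p_\theta x).
\end{equation*}
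Note that $P_\theta(1)=1$. By \eqref{eq:dual}, the linear form $\langle h/\|h\|,\cdot\rangle$ is a combination $\sum_{\theta\in\Theta(a)}c_\theta\chi_\theta$. Put
\begin{equation*}
\Phi_a=\sum_{\theta\in\Theta(a)}c_\theta\log|P_\theta| .
\end{equation*}
If $\exp Z$ is the hyperbolic part of $a$, then $\Phi_a(\exp sZ)=s|a|$. In particular $d\Phi_a\not\equiv0$.

\begin{lemma}\label{lem:first}
Suppose that $P_\theta(x)\neq0$ for all $\theta\in\Theta(a)$. Then the vectors $e_m=\lambda(a^mx)-mh$ are bounded as $m\to+\infty$. Moreover
\begin{equation*}
\chi_\theta(e_m)\longrightarrow\log|P_\theta(x)|\quad\text{for }\theta\in\Theta(a),
\end{equation*}
and $|a^mx|-m|a|\to\Phi_a(x)$.
\end{lemma}

\begin{proof}
Let $\theta\in\Theta(a)$, and divide $a^mx$ by the $m$-th power of the top eigenvalue of $a$ on $V_\theta$. The result converges to $p_\theta x$, whose spectral radius is $|P_\theta(x)|$. This gives the first limit.

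Since $a$ is semisimple, its $m$-th power has norm $O(e^{m\chi_\theta(h)})$ on every $V_\theta$. Hence $\chi_\theta(e_m)$ is bounded above for every $\theta$. For $\theta\notin\Theta(a)$ we also have $\theta(e_m)=\theta(\lambda(a^mx))\ge0$. Take $v=w=e_m$ in \eqref{eq:dual}. Every term on the right is at most a constant times $\|e_m\|$, so $e_m$ is bounded. Therefore
\begin{equation*}
\|mh+e_m\|-m\|h\|=\langle h/\|h\|,e_m\rangle+O(1/m),
\end{equation*}
which gives the second limit.
\end{proof}

A function such as $\Phi_a$ may well vanish on a Zariski dense set. The next lemma shows that a second twist rules this out.

\begin{lemma}\label{lem:second}
Let $G$ be a product of simple Lie groups, and let
\begin{equation*}
\Phi=\sum_jc_j\log|P_j|
\end{equation*}
be a finite sum, where $c_j\in\R$ and the $P_j$ are nonzero real regular functions on $G$. Let $b\in G$ be semisimple, with positive translation length in each factor. Let $U,V\subset G$ be Zariski dense. Suppose that
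\begin{equation*}
\Phi(ub^nv)=0\qquad(u\in U,\ v\in V,\ n\ge0)
\end{equation*}
whenever no $P_j$ vanishes at $ub^nv$. Then $d\Phi\equiv0$.
\end{lemma}

\begin{proof}
Write $b=e\exp Z$, with commuting elliptic and hyperbolic parts. After replacing $b$ by a power, we may assume that the closure of $\langle e\rangle$ in the usual topology is a compact torus $K$, possibly trivial.

Fix $u\in U$ and $v\in V$ with all $P_j(uv)\neq0$. For $(t,s)\in K\times\R$ we have finite sums
\begin{equation*}
P_j(u\,t\exp(sZ)\,v)=\sum_{\nu\in\R}p_{j,\nu}(t)\,e^{\nu s}
\end{equation*}
with real analytic coefficients. For each $j$ consider the coefficient with the largest $\nu$ among those which are not identically zero. Choose a nonempty open set $O\subset K$ on which all these leading coefficients are bounded away from zero. Factor out the leading terms and expand the logarithms:
\begin{equation}\label{eq:series}
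\Phi(u\,t\exp(sZ)\,v)=\kappa s+\sum_{\nu\ge0}F_\nu(t)\,e^{-\nu s}.
\end{equation}
The exponents lie in a finitely generated semigroup of nonnegative numbers, so only finitely many lie below any bound. The $F_\nu$ are continuous, and the series converges normally on $O\times[s_1,\infty)$ for some $s_1$.

The left side of \eqref{eq:series} vanishes at $(e^n,n)$ whenever $e^n\in O$ and $n\ge s_1$. Each point of $O$ is a limit of powers $e^n$ with $n\to\infty$. Hence $\kappa=0$. If some $F_\nu$ were not identically zero, we could take the least such $\nu$, multiply by $e^{\nu s}$, and pass to these limits. This would give $F_\nu=0$ on $O$. So \eqref{eq:series} vanishes identically on $O\times[s_1,\infty)$.

Differentiate in $s$ and clear denominators. The result is a real analytic identity, so it holds on all of $K\times\R$. At $(t,s)=(1,0)$ it gives
\begin{equation}\label{eq:rational}
\sum_jc_j\,\frac{dP_j(uZv)}{P_j(uv)}=0 ,
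\end{equation}
where $uZv$ is the tangent vector to $u\exp(sZ)v$ at $s=0$. The left side is a rational function of $(u,v)$, and the pairs considered are Zariski dense. So \eqref{eq:rational} holds for all $u,v\in G$ for which it is defined.

Fix $x$ with all $P_j(x)\ne0$, and put $v=u^{-1}x$. Then $d\Phi_x$ annihilates the right translate of $\Ad(u)Z$ for every $u\in G$. The vectors $\Ad(u)Z$ span an ideal of the Lie algebra. Since $Z$ is nonzero in each factor, this ideal is everything.
\end{proof}

\section{Rigidity of the energy function}\label{sec:rigid}

\begin{proof}[Proof of Theorem~A]
Clearly (3) implies (1), and (1) implies (2) by Lemma~\ref{lem:pinch}. Assume (2). By Goursat's lemma, the Zariski closure of the image of
\begin{equation*}
\rho=(\rho_1,\rho_2)
\end{equation*}
is either $G_1\times G_2$ or the graph of an isomorphism. Observe that if $\gamma\ne1$ and $\rho_i(\gamma)$ is semisimple, then $|\rho_i(\gamma)|>0$. Otherwise $\rho_i(\gamma)$ would generate an infinite discrete subgroup of a compact group.

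Suppose that the closure is $G_1\times G_2$, and apply \S\ref{sec:dense} to $\rho$. By Lemma~\ref{lem:curves} there are semisimple elements $a=(a_1,a_2)$ and $b$, and Zariski dense sets $U,V$, such that $a$, $b$ and all the elements
\begin{equation*}
a^m\,u\,b^n\,v\qquad(m,n\in\Z,\ u\in U,\ v\in V)
\end{equation*}
are images of nonseparating simple closed curves. By the observation, $a$ and $b$ have positive translation length in both factors. Write $ub^nv=(x_1,x_2)$. By (2),
\begin{equation*}
|a_1^mx_1|-m|a_1|=|a_2^mx_2|-m|a_2| .
\end{equation*}
Let $m\to\infty$. Lemma~\ref{lem:first} shows that the function
\begin{equation*}
\Phi(x_1,x_2)=\Phi_{a_1}(x_1)-\Phi_{a_2}(x_2)
\end{equation*}
vanishes at each point $ub^nv$ at which it is defined. By Lemma~\ref{lem:second}, $d\Phi\equiv0$. This contradicts $d\Phi_{a_1}\not\equiv0$.

So $\rho_2$ is the composition of $\rho_1$ with an isomorphism $G_1\to G_2$. The symmetric spaces are irreducible, so this isomorphism induces an equivariant homothety $X_1\to X_2$. Apply Lemma~\ref{lem:curves}(1) to $\rho_1$. It gives a nonseparating simple closed curve of positive translation length. By (2), the ratio of the homothety is one.
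\end{proof}

\begin{proof}[Proof of Corollary~B]
Let the automorphism $\phi$ of $\pi$ represent a mapping class preserving $E_\rho$. Then $E_{\rho\circ\phi}=E_\rho$. Apply Theorem~A to $\rho$ and $\rho\circ\phi$.
\end{proof}

\section{The simple limit cone}\label{sec:cone}

Assume the hypotheses of Theorem~C. The restriction on $G$ or $\rho$ is used only in the following lemma.

\begin{lemma}\label{lem:lox}
The join of $d+2$ disjoint rich pieces contains a nonseparating simple closed curve with loxodromic image.
\end{lemma}

\begin{proof}
If $\rho$ is Borel Anosov, any curve will do. Suppose that $G$ is complex. Let $z_i$ be the values of the roots on the semisimple part of $x$. Then $\prod_{i,j}(z_i\bar z_j-1)$ is a nonzero regular function of $x$, for the real structure on $G$. Where it does not vanish, $x$ is loxodromic. So Lemma~\ref{lem:curves}(1) applies.

Let $G=\PGL(n,\R)$. The entries of $\Ad\rho(\pi)$ lie in a finitely generated field, over which the ratios of eigenvalues of elements of $\rho(\pi)$ have bounded degree. So there is an integer $M$ such that any such ratio which is a root of unity has order dividing $M$. Let $Q$ be a nonzero conjugation-invariant regular function on $G$ whose nonvanishing expresses the following conditions on the eigenvalues $z_1,\dots,z_n$:
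\begin{equation*}
z_i^M\ne z_j^M\ \text{ if } i\neq j,\qquad z_iz_j\neq z_kz_l\ \text{ if }\{i,j\}\cap\{k,l\}=\emptyset .
\end{equation*}
Suppose that $a\in\rho(\pi)$ and $Q(a)\ne0$. Then two eigenvalues of $a$ have the same modulus only if they are complex conjugate, and their ratio is not a root of unity.

The first two pieces give a nonseparating simple closed curve whose image $a$ satisfies $Q(a)\ne0$. Suppose that $a$ is not loxodromic. Using one more rich piece, we shall find another such curve for which $\Theta$ is strictly larger. After at most $n-1\le d$ steps the lemma follows.

Order the eigenvalues by decreasing modulus, and suppose that $|z_i|=|z_{i+1}|$. On $\bigwedge^i\R^n$, a lift of $a$ has exactly two eigenvalues of largest modulus, $re^{\pm\sqrt{-1}\psi}$, and the rotation through $\psi$ has infinite order. Let $p$ be the spectral projection onto the corresponding real plane. Identify this plane with $\C$ so that $a$ acts by the scalar $re^{\sqrt{-1}\psi}$. For a matrix $u$, the restriction of $pu$ to the plane has the form
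\begin{equation*}
\zeta\longmapsto A\zeta+B\bar\zeta .
\end{equation*}
The condition $AB\ne0$ is Zariski open in $u$. It is nonempty, as one sees from matrices acting only on the plane of $z_i,z_{i+1}$. By Lemma~\ref{lem:curves}(2), after conjugating $a$, we may choose $u$ so that all $a^mu$ come from nonseparating simple closed curves, and
\begin{equation*}
AB\neq0,\qquad Q(u)\ne0,\qquad P_\theta(u)\ne0\ \text{ for }\theta\in\Theta(a).
\end{equation*}

By the Skolem--Mahler--Lech theorem~\cite{Lech}, the zero set of the exponential polynomial $m\mapsto Q(a^mu)$ is the union of a finite set and some residue classes modulo an integer $q$. It does not contain $0$. So $Q(a^mu)\ne0$ for all large multiples $m$ of $q$.

Let $m\to\infty$ through such multiples in such a way that $e^{\sqrt{-1}m\psi}A\to|A|$. Then $r^{-m}a^mu$ converges on $\bigwedge^i\R^n$ to an operator with eigenvalues $|A|+|B|$, $|A|-|B|$, and otherwise zero. This operator is proximal. Hence the $i$-th simple root belongs to $\Theta(a^mu)$ for large $m$. By Lemma~\ref{lem:first}, so do all the roots in $\Theta(a)$.
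\end{proof}

\begin{lemma}\label{lem:span}
Let $\varphi$ be a nonzero linear form on $\fa$. The join of $d+6$ disjoint rich pieces contains a nonseparating simple closed curve $\gamma$ such that $\rho(\gamma)$ is loxodromic and $\varphi(\lambda(\rho(\gamma)))\ne0$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:lox} and~\ref{lem:curves}, there are a loxodromic $a$, a semisimple $b$ with $|b|>0$, and Zariski dense sets $U,V$ such that all $a^mub^nv$ come from nonseparating simple closed curves in the join. Write $\varphi=\sum c_\theta\chi_\theta$, and put $\Phi=\sum c_\theta\log|P_\theta|$, using the functions $P_\theta$ attached to $a$. On the Cartan subspace determined by $a$ we have $\Phi\circ\exp=\varphi$, so $d\Phi\not\equiv0$. By Lemma~\ref{lem:second}, $\Phi$ is defined and nonzero at some point $x=ub^nv$. By Lemma~\ref{lem:first}, $a^mx$ is loxodromic for large $m$, and
\begin{equation*}
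\varphi(\lambda(a^mx))=m\,\varphi(\lambda(a))+\Phi(x)+o(1).
\end{equation*}
This is nonzero for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $r=\dim\fa$. Apply Lemma~\ref{lem:span} $r$ times, with new pieces each time, taking $\varphi$ to vanish on the vectors already found. We get nonseparating simple closed curves in disjoint pieces, whose images $a_1,\dots,a_r$ are loxodromic with linearly independent Jordan projections.

Now use Lemma~\ref{lem:curves}(2). Let $p_{\theta,i}$ be the projection onto the attracting line of $a_i$ in $V_\theta$. Since $V_\theta$ is irreducible, we may choose $u_i\in U_i$ with $p_{\theta,i}\,u_i\,p_{\theta,i+1}\neq0$ for all $\theta$ and all $i$ modulo $r$. Then $p_{\theta,1}u_1\cdots p_{\theta,r}u_r$ has rank one and nonzero trace. As in Lemma~\ref{lem:first},
\begin{equation*}
\lambda(a_1^{n_1}u_1\cdots a_r^{n_r}u_r)=n_1\lambda(a_1)+\dots+n_r\lambda(a_r)+O(1)
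\end{equation*}
as all $n_i\to\infty$. So the simple limit cone contains the simplicial cone spanned by the $\lambda(a_i)$.
\end{proof}

\section{When a core exists}\label{sec:when}

\begin{proof}[Proof of Theorem~D]
Projection onto a closed convex set does not increase energy. So a convex cocompact representation has a harmonic core.

Conversely, suppose that $\rho$ has one. By Proposition~\ref{prop:core} the simple limit cone is a ray. By Theorem~C, $G$ has rank one. If $\rho$ is Borel Anosov, or if $G=\PGL(2,\R)$, then $\rho$ is convex cocompact.

There remains the case $G=\PSLtC$. The extremal length $\Ext_\sigma(\gamma)$ is the reciprocal of the largest modulus of a cylinder about $\gamma$. By \eqref{eq:lower} and Proposition~\ref{prop:core}, every simple closed curve satisfies
\begin{equation*}
E_\rho(\sigma)\,\Ext_\sigma(\gamma)\ \ge\ |\rho(\gamma)|^2\ \ge\ \varepsilon_0^2\,\ell_0(\gamma)^2\ \ge\ \varepsilon_1\Ext_{\sigma_0}(\gamma)
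\end{equation*}
with $\varepsilon_1>0$ fixed. By Kerckhoff's formula~\cite{Kerckhoff}, the Teichm\"uller distance from $\sigma_0$ to $\sigma$ is $\frac12\log\sup_\gamma\Ext_{\sigma_0}(\gamma)/\Ext_\sigma(\gamma)$. Hence $E_\rho$ is proper. By \cite[Theorem~D]{GW}, a discrete embedding in $\PSLtC$ with proper energy is convex cocompact.
\end{proof}

Proposition~\ref{prop:core} has two further consequences which do not need large genus.

\begin{proposition}
\begin{enumerate}
\item Let $g\ge3$. The holonomy of a convex projective structure on $S$ has a harmonic core if and only if the structure is hyperbolic.
\item Let $g\ge2$, and let $\rho$ be a Zariski dense discrete embedding in any simple Lie group of rank at least two. Then the restriction of $\rho$ to some finite cover of $S$ has no harmonic core.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The holonomy $\rho$ is a Hitchin representation in $\mathsf{SL}(3,\R)$. Suppose that it has a core. Proposition~\ref{prop:core} gives $\lambda(\rho(\gamma))=\lambda(\rho(\gamma)^{-1})$ for every simple closed curve $\gamma$. So $\rho$ and its dual have the same spectral radius on simple closed curves. For $g\ge3$, two Hitchin representations with this property are conjugate \cite{BCL}. Thus the irreducible representation $\rho$ preserves a nondegenerate quadratic form, and the structure is hyperbolic. Conversely, the holonomy of a hyperbolic structure acts cocompactly on a totally geodesic plane in $X$.

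(2) By Benoist's theorem, two elements of $\rho(\pi)$ have linearly independent Jordan projections. By Scott's theorem~\cite{Scott}, the corresponding closed geodesics are both covered by simple closed curves in some finite cover. Apply Proposition~\ref{prop:core} to that cover.
\end{proof}

\section{Speculation}

We expect Theorems~C and~D to hold for every simple Lie group. For Theorem~C, and hence for the conclusion that a harmonic core forces rank one, the only missing step is Lemma~\ref{lem:lox}. One must produce a single loxodromic simple closed curve. In a group such as $\mathsf{SO}(p,q)$ this is not a Zariski open condition.

It is also natural to ask how far $g_0$ can be lowered. The results of \cite{BC,BCL} suggest that $g\ge3$ may suffice in Theorem~A for Borel Anosov representations. Our method spends new handles each time it gains a dimension, so a different idea would be needed.

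Theorem~A says that every property of $\rho$ is encoded in $E_\rho$, but not how to read it off. The outstanding case is discreteness. Must a representation in $\PSLtC$ with proper energy be quasi-Fuchsian, if it is not assumed to be a discrete embedding? Bowditch's analogous conjecture for the once-punctured torus was recently proved by Tan, Zhang and Zhang~\cite{TZZ}. In higher rank, Tholozan and Wang~\cite{TW} found nondiscrete representations which are Anosov along all simple geodesics. The present paper does not decide the question for $\PSLtC$.

\end{document}
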